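# The maximum of the characteristic polynomial of β-ensembles: a proof of the Fyodorov–Simm conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and every regular one-cut analytic potential, we prove that the centred log-characteristic polynomial of the β-ensemble has a maximum which converges in law after recentring. The limit is a Gumbel variable shifted by the logarithm of a weighted critical multiplicative chaos. For the GUE it is the law predicted by Fyodorov and Simm, up to the value of an additive constant. The proof rests on a new exchange inequality for log-gases. This inequality also gives bulk universality in total variation for any $o(N)$ consecutive eigenvalues.

## 1. Introduction

Fix $\beta>0$, and let $\lambda_1<\dots<\lambda_N$ have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-\frac{\beta N}{2}\sum_i V(\lambda_i)}.$$
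We make the assumptions of [BMP, BSZ], normalized by an affine change of variable:

- $V$ is real analytic.
- $V'(x)\ge c$ and $\sup_{M_0\le y\le x}V'(y)/y\le CV(x)$ for $x\ge M_0$, and likewise for $V(-x)$.
- The equilibrium density $\rho$ is supported on $[-1,1]$, where it is $\sqrt{1-x^2}$ times a positive analytic function.
- $V(x)/2-\int\log|x-t|\rho(t)dt$ attains its minimum only on $[-1,1]$.

The Gaussian ensembles correspond to $V=2x^2$. Let $F$ be the distribution function of $\rho$, and put
$$\nu=\sum_j\delta_{\lambda_j}-N\rho,\qquad L_N(z)=\int\log|z-\lambda|\,d\nu(\lambda),$$
$$\gamma=\sqrt{2\beta},\qquad m_N=\sqrt{2/\beta}\,\big(\log N-\tfrac34\log\log N\big).$$

### Previous results

Bourgade, Sodin and Zeitouni [BSZ] showed that the Paley–Wiener excess of $\mathrm{Sine}_\beta$ is decided by the maximum of its regularized logarithmic potential. On an interval of length $T$ they locate that maximum to within $o(\sqrt{\log T})$. The central problem about such maxima, going back to Fyodorov, Hiary and Keating [FHK], is to find their limit law.

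For the circular ensemble (CβE) this problem is solved. Chhaibi, Madaule and Najnudel [CMN] proved tightness, Paquette and Zeitouni [PZ] proved convergence, and Lambert, Najnudel, Paquette and Zeitouni [LNPZ] identified the limit. These proofs use the independence of the Verblunsky coefficients.

On the line, Fyodorov and Simm [FS] predicted the limit law for the GUE. Bourgade, Mody and Pain [BMP, §1.3] proposed that $\max_{[-1,1]}L_N-m_N$ converges for general $\beta$ and $V$. The leading order was found in [LP] for $\beta=2$ and in [BLZ] for all $\beta$. Augeri and Zeitouni [AZ] obtained the $\log\log N$ term for Jacobi matrix models that include the Gaussian ensembles. To our knowledge tightness was open even for the GUE; see the survey in [LNPZ, §1.3].

### New results

Let $X$ be the centred Gaussian field on $[-1,1]$ with covariance $-\beta^{-1}\log(2|x-y|)$. Its critical chaos is
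$$\mathsf M(dx)=\lim_{t\uparrow1}\frac1{1-t}\,e^{t\gamma X(x)-\frac12t^2\gamma^2\mathbb EX(x)^2}dx. \tag{1}$$
Throughout, $\mathcal E$ is an independent standard exponential variable, so that $-\log\mathcal E$ is Gumbel. The constant $c_\beta\in(0,\infty)$ is the one for the circle, defined in (2) below.

**Theorem 1.** For every continuous $\varphi\ge0$ on $[-1,1]$,
$$\sup_{[-1,1]}\varphi\, e^{\gamma(L_N-\mathbb EL_N-m_N)}\ \Longrightarrow\ \frac{2\pi^2c_\beta}{\mathcal E}\int\varphi\,\rho^2\,d\mathsf M .$$
In particular,
$$\gamma\Big(\sup_{[-1,1]}(L_N-\mathbb EL_N)-m_N\Big)\ \Longrightarrow\ -\log\mathcal E+\log\Big(2\pi^2c_\beta\int\rho^2\,d\mathsf M\Big).$$

**Corollary 2 (the Fyodorov–Simm law).** For the Gaussian β-ensemble, denote the last limit by $-y$. There are constants $C,K_\beta>0$ such that, with $G$ the Barnes function,
$$\mathbb E e^{sy}=C\,K_\beta^{\,s}\,\frac{\Gamma(s+1)\,\Gamma(s+3)\,G(s+\frac72)^2}{G(s+1)\,G(s+6)},\qquad s\ge0.$$

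The shift $\log K_\beta$ is determined by $c_\beta$. That constant is implicit already on the circle, and we do not evaluate it.

Without centring by the expectation, the conjecture of [BMP] has a sharp threshold, caused by the spectral edges.

**Theorem 3.** If $\beta<38+12\sqrt{10}$, then $\max_{[-1,1]}L_N-m_N$ converges in law to a randomly shifted Gumbel variable. If $\beta\ge38+12\sqrt{10}$, it is not tight.

These results come from a comparison with the circle. To label the CβE of size $M$, give $\theta_1<\dots<\theta_M<\theta_1+2\pi$ the density proportional to
$$\varpi(\bar u)\prod_{i<j}|e^{\mathrm i\theta_i}-e^{\mathrm i\theta_j}|^\beta,\qquad \bar u=\frac1M\sum_i\Big(\frac{M\theta_i}{2\pi}-i+\frac12\Big),\qquad \varpi(t)=\frac12\int_{t-1/2}^{t+1/2}e^{-|v|}dv.$$
A cyclic relabelling changes $\bar u$ by one, and $\sum_{k\in\mathbb Z}\varpi(t+k)=1$. So the points $e^{\mathrm i\theta_i}$ form exactly a CβE. Note that $|(\log\varpi)'|\le1$.

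**Theorem 4.** Take $M=N$. Fix $\delta>0$ and let $\mathcal I_N\subset[\delta N,(1-\delta)N]$ be intervals of integers. Put $\xi=(NF(\lambda_i))_{i\in\mathcal I_N}$ and $\xi^\circ=(N\theta_i/2\pi)_{i\in\mathcal I_N}$.

1. The laws of $\xi$ and $\xi^\circ$ are mutually contiguous.
2. For each $\varepsilon>0$ there is a bounded continuous function $H$ of finitely many smooth averages $\frac1N\sum_i f(\frac iN)(\frac{N\theta_i}{2\pi}-i)$ such that
$$\limsup_N\ \sup_A\big|\mathbb P(\xi\in A)-\mathbb E[H;\,\xi^\circ\in A]\big|\le\varepsilon .$$
3. If $|\mathcal I_N|=o(N)$, then $d_{TV}(\xi,\xi^\circ)\to0$.

Bulk universality for finitely many particles is due to [BEY, Shc2, BFG]. The global changes of variables in [Shc2, BFG] compare ensembles on the line, and do not compare an interval with a circle.

**Corollary 5.** For $0<a<b<1$, the sequence $\pi\max_{aN\le i\le bN}|NF(\lambda_i)-i|-m_N$ is tight.

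The leading order of this rigidity estimate was obtained in [CFLW, BLZ].

### Method

We take one configuration on the line and one on the circle. We exchange a macroscopic block of particles between them, interpolating slowly at its ends. A four-function form of the Prékopa–Leindler inequality shows that this costs no entropy. Convexity bounds the energy cost by smooth linear statistics alone. Hence, given those statistics, the two blocks have asymptotically the same law. The inequality is uniform over scales, so it also controls the edges.

## 2. Results used

A superscript $\circ$ refers to the circle. We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm, $q<\infty$.

**(K1) Local law** [BMP, Theorem 1.1, Remark 1.2, Corollary 1.6, §2.1]. Let $D(z)=\int(\lambda-z)^{-1}d\nu$. For some $\eta_0>0$,
$$\|D(z)\|_q\le C_q/|\operatorname{Im}z|\qquad\text{if } |\operatorname{Re}z|\le1+2\eta_0,\quad 0<|\operatorname{Im}z|\le2\eta_0 .$$
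For $0\le t\le N^{2/3}$ we have $\mathbb P(\max_j|\lambda_j|>1+tN^{-2/3})\le Ce^{-ct^{3/4}}$. Outside a fixed compact set, the intensity of the particles is at most $Ne^{-cNV}$.

The Stieltjes transform $\mathfrak s$ of $\rho$ satisfies $\mathfrak s^2+V'\mathfrak s+\int\frac{V'(t)-V'(z)}{t-z}\rho(t)dt=0$. The function $(2\mathfrak s+V')/\sqrt{z^2-1}$ is analytic and nonzero in the above rectangle.

**(K2) Central limit theorem** [Joh, Shc1, BLS]. For smooth $f$ with Chebyshev coefficients $f_k$, the variable $\int f\,d\nu$ converges to a Gaussian with variance $\frac1{2\beta}\sum_k kf_k^2$ and mean $\int f\,d\nu_V$. Here $\nu_V$ is a finite signed measure on $[-1,1]$ with a smooth density in $(-1,1)$. In particular $L_N\Rightarrow X+b$ as distributions on $(-1,1)$, where $b(z)=\int\log|z-t|\,d\nu_V(t)$.

**(K3) The circle.** Let $p_k=\sum_je^{\mathrm ik\theta_j}$. Then $\mathbb E|p_k|^2\le Ck$, and the $p_k$ converge to independent complex Gaussians of variance $2k/\beta$ [JM]. Thus $L^\circ(\theta)=\sum_j\log|e^{\mathrm i\theta}-e^{\mathrm i\theta_j}|$ converges to the Gaussian field $X^\circ$ with covariance $-\beta^{-1}\log|e^{\mathrm i\theta}-e^{\mathrm i\theta'}|$.

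Also $\pi\max_i|M\theta_i/2\pi-i|=m_M+O_{\mathbb P}(1)$ [CMN]. Locally, the CβE converges to a stationary process of intensity one [KS].

**(K4) Chaos** [Ber, Sha, Pow]. Suppose a Gaussian field has covariance $-\beta^{-1}\log|x-y|$ plus a smooth function. Its subcritical chaos is the limit in probability of mollified exponentials, and is independent of the approximation. The limit (1) exists in probability and is a constant multiple of the derivative chaos. It has no atoms and charges every interval.

This applies to $X$ up to $\pm1$, because $X$ plus an independent Gaussian constant extends to a larger interval. Define $\mathsf M^\circ$ by (1) from $X^\circ$ and $d\theta$.

**(K5) Extremes on the circle** [PZ, LNPZ]. There is $c_\beta\in(0,\infty)$ such that, for continuous $\varphi\ge0$,
$$\max_\theta\ \varphi\, e^{\gamma(L^\circ-m_M)}\Longrightarrow c_\beta\,\mathsf M^\circ(\varphi)/\mathcal E. \tag{2}$$
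For $\varphi=1$ this is [PZ, Theorem 1.1], combined with the theorem of [LNPZ, §1.2] that the derivative measure $\mathscr D_\infty$ of [PZ] is a constant multiple of $\mathsf M^\circ$.

The weighted form follows from the Poisson approximation in [PZ, §1.3] and the proof of Theorem 1.1 given there. Cut the circle into arcs of length $2\pi k/M$, and let $M\to\infty$ and then $k\to\infty$. The positions and heights of the large arc maxima of $e^{\gamma(L^\circ-m_M)}$ are approximated by a Poisson process of intensity $\mathscr D_\infty\otimes\pi_k$, with $\pi_k$ deterministic. The case $\varphi=1$ forces $\pi_k(t,\infty)\to c/t$ for every $t>0$. The void probabilities then give (2).

The same results for the imaginary part of the logarithm show that the estimate $m_M+O_{\mathbb P}(1)$ in (K3) also holds for the maximum over $aM\le i\le bM$.

## 3. Windows

We compare the line with a circle of size $M$ in two kinds of windows. Each is described by a central index $i_0$ and a size $n$.

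- **Bulk:** $i_0=\lfloor N/2\rfloor$, $n=\lfloor c_*N\rfloor$ with $c_*<\frac12$ fixed, and $M=N$.
- **Edge:** $n$ is a power of two with $n/N$ small, $i_0=2n$, and $M=4n$.

Always $n$ exceeds a large constant. All estimates are uniform in $n$ and $N$. For $|s|\le1$ define the charts
$$T(s)=F^{-1}\Big(\frac{i_0-\frac12+ns}N\Big),\qquad T^\circ(s)=\exp\Big(2\pi\mathrm i\,\frac{i_0-\frac12+ns}M\Big).$$
With $w=(n/N)^{2/3}$ we have $T'\asymp w$ and $|T^{(k)}|\le C_kw$ for $k\ge1$. The particle coordinates are
$$x_i=\frac{NF(\lambda_{i_0+i})-i_0+\frac12}{n},\qquad y_i=\frac{M\theta_{i_0+i}/2\pi-i_0+\frac12}{n}.$$
We state the following definitions for the line. They apply equally to the circle.

Fix compact intervals $I_0\Subset I_1\Subset\dots\Subset I_5\Subset(-1,1)$. The **core** of a configuration is the vector $(x_i)_{i/n\in I_1}$.

Let $\chi$ be a smooth even bump, equal to one near $0$ and nonincreasing on $[0,\infty)$. Take its support small compared with the separations between the intervals. Put
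$$g(t)=\int_{|t|}^\infty\chi(v)\frac{dv}v .$$
Then $g+\log|\cdot|$ is smooth. For $t>0$ we have $0\le-g'\le1/t$, $0\le g''\le C/t^2$ and $|g'''|\le C/t^3$.

On $I_4$ we split the field into a local part and a smooth part:
$$L_N(T(s))=\Lambda(s)+h(s),\qquad \Lambda(s)=n\int g-\sum_jg(s-x_j).$$
The sum runs over the particles in the chart.

Let $\epsilon=\min(\beta,2)/22$, $u_i=nx_i-i$ and $a_i=n(x_{i+1}-x_i)$. A configuration is **rigid** if $|u_i|\le n^\epsilon$ whenever $i/n\in I_5$. In that case $\Lambda|_{I_0}$ is a function of the core. A rigid configuration is **regular** if also
$$\sum_{i/n\in I_3}a_i^{-2}\le n^{2-6\epsilon}.$$

Finally, take a smooth $\chi_0$ equal to one on $I_3$ and supported in $I_4$. Set
$$U=\frac1n\sum_i\chi_0(i/n)\,u_i\,\delta_{i/n}\in H^{-2}(\mathbb R)$$
on rigid configurations, and $U=0$ otherwise. We write $\|U\|$ for its $H^{-2}$ norm. The macroscopic data and their size are
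$$Z=(U,h)\in H^{-2}\times C^3(I_4),\qquad S=\|U\|+\|h'\|_{C^2}.$$

**Lemma 3.1.**

(a) On the line, $\|S\|_q\le C_q$ and $\mathbb P(\text{not rigid})\le C_qn^{-q}$. In edge windows, $\big\|\sup_{I_4}|h-L_N(-1+\mathrm iw)|\big\|_q\le C_q$.

(b) On the circle, $S+\sup|h|$ is tight and $\mathbb P^\circ(\text{rigid})\to1$ as $n\to\infty$.

(c) In a bulk window, $Z\Rightarrow Z_\infty=(U_\infty,h_\infty)$ and $Z^\circ\Rightarrow Z_\infty^\circ$. Both limits satisfy
$$\mathbb E\langle U_\infty,f\rangle^2\le C\|f\|_{L^{3/2}}^2. \tag{3}$$
Jointly, $\Lambda$ converges in the interior of $I_0$ to $\Lambda[U_\infty]$, where $\langle\Lambda[U],f\rangle=-\langle U,f'*g\rangle$.

*Proof.* Call $f$ *$\ell$-tame* if the following two conditions hold.

- $|f^{(k)}|\le C\ell^{-k}$ for $k\le2$.
- Outside a rectangle of diameter $O(\ell)$ contained in $\{|\operatorname{Re}z|\le1+\eta_0,\ |\operatorname{Im}z|\le\eta_0\}$, $f$ agrees with a holomorphic function, possibly zero, that is $O(1)$ and vanishes at infinity.

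Glue $f(x)+\mathrm i\eta f'(x)$ to that holomorphic function with a cutoff at scale $\ell$. The resulting extension $\tilde f$ has $|\bar\partial\tilde f|\le C|\operatorname{Im}z|\ell^{-2}$, with $\bar\partial\tilde f$ supported on a set of area $O(\ell^2)$. Since $\int f\,d\nu=\frac1\pi\int\bar\partial\tilde f\,D$, (K1) gives
$$\Big\|\int f\,d\nu\Big\|_q\le C_q\qquad\text{for tame }f. \tag{4}$$

(a) Each derivative $h^{(k)}(s)$, $k\ge1$, is the integral of a $w$-tame function against $\nu$. So is $h(s)-L_N(-1+\mathrm iw)$ in an edge window. Sobolev's inequality gives the bounds on $h$.

Outside an event of probability $Ce^{-c\sqrt n}$, no particle lies to the left of $-1-cw$. Smooth the indicator of $[-1-cw,T(s)]$ at scale $w$ on the left and at scale $w/n$ on the right. The result is a sum of $O(\log n)$ tame functions. By (4), Markov's inequality and a union bound over $s\in\mathbb Z/n$, rigidity fails with probability $O(n^{-q})$.

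Given $f$, let $\Phi(s)=-\int_s^1\chi_0f$. Regard $\Phi$ as a function of $\lambda=T(s)$, extend it by constants, and cut it off to the left of $-1-cw$. On the preceding good events, Taylor's formula gives
$$\int\Phi\,d\nu=\sum_i\Big(\Phi(x_i)-n\int_{(i-1/2)/n}^{(i+1/2)/n}\Phi\Big)=\langle U,f\rangle+O(\|f\|_{C^1}n^{2\epsilon-1}). \tag{5}$$
The total variation of $U$ is always $O(n^\epsilon)$. Hence $\|\langle U,f\rangle\|_q\le C_q\|f\|_{C^1}$. Taking $f$ to be an exponential bounds all moments of $\|U\|_{H^{-7/4}}$. This proves (a), and also tightness of $U$ in $H^{-2}$.

(b) Use (K3) in place of (4). In (5), take $\Phi$ to be a periodic primitive of $\chi_0f$ minus its mean, and add $\bar u\int\chi_0f$ to the left side.

(c) Convergence follows from tightness, (5), (K2) and (K3). On the circle, $\bar u$ is independent of the configuration rotated by $-2\pi\bar u/M$, so it is asymptotically independent of the $p_k$.

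The limiting variance of $\int\Phi\,d\nu$ is a squared $H^{1/2}$ seminorm of $\Phi$, and its mean is $O(\sup|\Phi|)$. The embedding $W^{1,3/2}\subset H^{1/2}\cap L^\infty$ gives (3). The last claim is (5) with $\Phi=f*g$. ∎

Let $p$ be the density of the configuration, with chart coordinates used for the particles being moved. Set
$$R(s,t)=\log|T(s)-T(t)|+g(s-t),\qquad R_0(s)=\log|T'(s)|-\tfrac\beta2R(s,s).$$
All derivatives of positive order of $R$ and $R_0$ are uniformly bounded.

Suppose two ordered configurations $\omega,\tilde\omega$ differ only by moving particles within $I_4$. Put $\sigma=\sum_i(\delta_{\tilde x_i}-\delta_{x_i})$. Then $\tilde h-h=\int R(\cdot,t)\,d\sigma(t)$, and
$$\log\frac{p(\tilde\omega)}{p(\omega)}=-\beta\sum_{i<j}\big[g(\tilde x_j-\tilde x_i)-g(x_j-x_i)\big]+\int(\beta h+R_0)\,d\sigma+\frac\beta2\iint R\,d\sigma\,d\sigma+O\Big(\Big|\int s\,d\sigma\Big|\Big). \tag{6}$$
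To check this, write the pair interaction as $R-g$ and expand the $R$ part in $\sigma$. Then use that $V/2-\int\log|\cdot-t|\rho(t)dt$ is constant on $[-1,1]$. The error term occurs only on the circle, where it comes from $\varpi$.

**Lemma 3.2.** On the line, $\mathbb P(\text{not regular})\le Cn^{-\epsilon}$. On the circle, $\mathbb P^\circ(\text{regular})\to1$.

*Proof.* Let $\Omega$ be the event that the configuration is rigid and $S\le n^\epsilon$. Fix $i$ with $i/n\in I_3$. Put $k=i+\lceil10n^\epsilon\rceil$ and $z_j=nx_j$.

Condition on all particles except $i+1,\dots,k-1$, and on the ratios
$$r_j=\frac{z_k-z_j}{z_k-z_{i+1}},\qquad i<j<k.$$
Set $r_j=0$ for other $j$. The only remaining variable is the gap $a=a_i$, and $\partial_az_j=r_j$. Let $q(a)$ be its conditional density.

Suppose this fibre meets $\Omega\cap\{a\le1\}$. For $a\in(0,1]$, a pair $j<l$ contributes $\beta\chi(x_l-x_j)(r_l-r_j)/(z_l-z_j)$ to $(\log q)'$. There are three cases.

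- Pairs with $j\le i$ contribute nonnegatively, and $(i,i+1)$ contributes $\beta/a$.
- Pairs with $i<j<l\le k$ contribute $-\beta/(z_k-z_{i+1})$ each, so $O(n^\epsilon)$ in total.
- Pairs with $i<j<k<l$ contribute at least $-\beta/(z_l-z_{i+1})$ each, so $O(n^\epsilon\log n)$ in total.

The Jacobian $(z_k-z_{i+1})^{k-i-2}$ and the remaining terms of (6) contribute $O(1)$. So $q(a)a^{-\beta}\exp(n^{2\epsilon}a)$ increases on $(0,1]$. Comparing $[0,t]$ with $[\frac12n^{-2\epsilon},n^{-2\epsilon}]$ gives
$$\mathbb P(a_i\le t,\ \Omega)\le C(n^{2\epsilon}t)^{1+\beta}.$$

Let $\kappa=1+11\epsilon$, so that $\kappa\le2$ and $\kappa<1+\beta$. Then $\mathbb E[a_i^{-\kappa};\Omega]\le Cn^{2\epsilon\kappa}$. Since $\sum a_i^{-2}\le(\sum a_i^{-\kappa})^{2/\kappa}$, Markov's inequality gives
$$\mathbb P(\Omega,\ \text{not regular})\le Cn^{1-\kappa+5\epsilon\kappa}\le Cn^{-\epsilon}.$$
The argument applies to both gases, and Lemma 3.1 bounds the probability of $\Omega^c$. ∎

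## 4. The exchange inequality

The next lemma is a coordinatewise form of the four-function Prékopa–Leindler inequality of Cordero-Erausquin and Maurey [CM]. See [MMR] for transport proofs of such inequalities.

**Lemma 4.1.** Let $\zeta\in[0,1]^m$, and let $f_1,\dots,f_4\ge0$ be Borel functions on $\mathbb R^m$. Suppose that, with coordinatewise products,
$$f_1(x)f_2(y)\le f_3\big((1-\zeta)x+\zeta y\big)\,f_4\big(\zeta x+(1-\zeta)y\big)\qquad\text{for all }x,y.$$
Then $\int f_1\int f_2\le\int f_3\int f_4$.

*Proof.* By integrating one coordinate at a time, we may take $m=1$. By truncation we may assume $0<\int f_1,\int f_2<\infty$.

Let $x(t),y(t)$, $0<t<1$, be the quantile functions of the normalized $f_1,f_2$. Almost everywhere, $f_1(x)x'=\int f_1$ and $f_2(y)y'=\int f_2$. The functions $\tilde x=(1-\zeta)x+\zeta y$ and $\tilde y=\zeta x+(1-\zeta)y$ are increasing, and $\tilde x'\tilde y'\ge x'y'$. By Cauchy–Schwarz,
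$$\int f_3\int f_4\ge\Big(\int_0^1\sqrt{f_3(\tilde x)f_4(\tilde y)\,\tilde x'\tilde y'}\,dt\Big)^2\ge\int f_1\int f_2.\qquad∎$$

Fix a smooth function $\alpha$ equal to $\pi/2$ on $I_1$ and supported in $I_2$. Put $\zeta=\sin^2\alpha$, $\alpha_i=\alpha(i/n)$ and $\zeta_i=\zeta(i/n)$.

Given regular configurations $\omega$ on the line and $\omega^\circ$ on the circle, define $\tilde\omega,\tilde\omega^\circ$ by
$$\tilde x_i=(1-\zeta_i)x_i+\zeta_iy_i,\qquad \tilde y_i=\zeta_ix_i+(1-\zeta_i)y_i\qquad(i/n\in I_2).$$
The other particles stay fixed. This operation exchanges the two cores. Write $\Delta=\|U-U^\circ\|+n^{-\epsilon}$.

**Proposition 4.2.** The new configurations are ordered and rigid. They satisfy $\|\tilde Z-Z\|+\|\tilde Z^\circ-Z^\circ\|\le C\Delta$ and
$$p(\omega)\,p^\circ(\omega^\circ)\le e^{C(1+S+S^\circ)\Delta}\,p(\tilde\omega)\,p^\circ(\tilde\omega^\circ). \tag{7}$$
Consequently, suppose $f_1,\dots,f_4\ge0$, that $f_1,f_2$ vanish off the regular configurations, and that
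$$e^{C(1+S+S^\circ)\Delta}f_1(\omega)f_2(\omega^\circ)\le f_3(\tilde\omega)f_4(\tilde\omega^\circ)$$
for all regular pairs. Then
$$\mathbb Ef_1\ \mathbb E^\circ f_2\le\mathbb Ef_3\ \mathbb E^\circ f_4. \tag{8}$$

*Proof.* **Order.** Rigidity is preserved by convex combinations. Put $v_i=n(y_i-x_i)=O(n^\epsilon)$. Then
$$\tilde a_i=(1-\zeta_i)a_i+\zeta_ia_i^\circ+(\zeta_{i+1}-\zeta_i)v_{i+1}.$$
The last term is $O(n^{\epsilon-1})$, while regularity gives $a_i,a_i^\circ\ge n^{3\epsilon-1}$. So $\tilde a_i\ge\frac12\min(a_i,a^\circ_i)$, and likewise for $\tilde a_i^\circ$.

**Smooth terms.** For smooth $f$, Taylor's formula gives
$$\int f\,d\sigma=\langle U^\circ-U,\zeta f'\rangle+O(\sup|f''|\,n^{2\epsilon-1})=O(\|f'\|_{C^2}\Delta).$$
The same bound holds on the circle. Hence all terms of (6) except the first are $O((1+S+S^\circ)\Delta)$, and $\|\tilde h-h\|_{C^3}\le C\Delta$. Also
$$\tilde U=U+\zeta(U^\circ-U),\qquad \tilde U^\circ=U+(1-\zeta)(U^\circ-U). \tag{9}$$
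This gives the bound on $\tilde Z$ and $\tilde Z^\circ$.

**Singular terms.** Only pairs $i<j$ with $i/n,j/n\in I_3$ contribute. For such a pair put
$$A=x_j-x_i,\qquad P=\frac{\zeta_jv_j-\zeta_iv_i}n,\qquad Q=\frac{(1-\zeta_j)v_j-(1-\zeta_i)v_i}n .$$
Its separations in $x,\tilde x,\tilde y,y$ are $A$, $A+P$, $A+Q$ and $A+P+Q$. The total change of its interaction is
$$g(A+P)+g(A+Q)-g(A)-g(A+P+Q)=-PQ\,g_{ij},$$
where
$$g_{ij}=\int_0^1\!\!\int_0^1g''(A+sP+tQ)\,ds\,dt\ \ge0 .$$
Expanding the product gives the key identity
$$n^2PQ=(v_j\sin\alpha_j\cos\alpha_j-v_i\sin\alpha_i\cos\alpha_i)^2-v_iv_j\sin^2(\alpha_j-\alpha_i).$$
Dropping the square, the sum of the changes is at most
$$n^{-2}\sum_{i<j}v_iv_j\sin^2(\alpha_j-\alpha_i)\,g_{ij}. \tag{10}$$

If $j-i\le4n^\epsilon$, then $g_{ij}\le Cn^2(a_i^{-2}+(a_i^\circ)^{-2})$. By regularity, these pairs contribute at most
$$Cn^{5\epsilon-2}\sum_i\big(a_i^{-2}+(a^\circ_i)^{-2}\big)\le Cn^{-\epsilon}.$$

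If $j-i>4n^\epsilon$, all four separations are within $2n^{\epsilon-1}$ of $(j-i)/n$. Replacing $g_{ij}$ by $g''((j-i)/n)$ costs $O(n^{3\epsilon-2}/(j-i))$ per pair, and $O(n^{3\epsilon-1}\log n)$ in total.

The kernel $\mathcal K(s,t)=\sin^2(\alpha(s)-\alpha(t))\,g''(s-t)$ extends smoothly across the diagonal and is supported in $I_3^2$. Restoring the pairs near the diagonal costs $O(n^{3\epsilon-1})$. Thus (10) equals
$$\tfrac12\big\langle(U^\circ-U)^{\otimes2},\mathcal K\big\rangle+O(n^{-\epsilon})\le C\Delta^2+Cn^{-\epsilon}.$$
Since $\Delta\le1+S+S^\circ$, this proves (7).

For (8), fix the unmoved particles of both gases. Apply Lemma 4.1 to $f_1p$, $f_2p^\circ$, $f_3p$, $f_4p^\circ$ as functions of the moved coordinates, extended by zero. Then integrate over the unmoved particles. ∎

**Corollary 4.3.** For every Borel set $A$ of cores and every large enough $r$,
$$\mathbb P(A,\ \text{regular},\ S\le r)\le 2e^{Cr^2}\,\mathbb P^\circ(A,\ \text{rigid},\ \sup|h|\le Cr),$$
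$$\mathbb P^\circ(A,\ \text{regular},\ S\le r)\le 2e^{Cr^2}\,\mathbb P(A).$$

*Proof.* For the first bound, let $f_1$ and $f_4$ be the indicators of the two events. Take $f_3=e^{Cr^2}$ and $f_2=\mathbf 1\{\text{regular},\ S+\sup|h|\le r\}$. Then $\mathbb E^\circ f_2\ge\frac12$, and (8) applies. The second bound is proved in the same way. ∎

## 5. Universality given the macroscopic field

In this section the window is a bulk window.

Corollary 4.3 and Lemmas 3.1 and 3.2 show that the laws of the two cores are mutually contiguous. This is Theorem 4(1), since $c_*$ and the intervals can be chosen so that the core contains $\mathcal I_N$. Contiguity preserves tightness, so Corollary 5 follows from the last statement in (K5).

Now choose a second chain of intervals whose core contains $I_4$. On rigid configurations, $U$ is a function of that larger core. Contiguity therefore gives
$$\text{the laws of }U_\infty\text{ and }U^\circ_\infty\text{ are mutually absolutely continuous.} \tag{11}$$

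**Proposition 5.1.** Let $A_n$ be Borel sets of cores, and let $\Phi:H^{-2}\to[0,1]$ be measurable. Suppose that for all bounded continuous $\Psi$,
$$\mathbb E^\circ[\Psi(U^\circ);A_n]\to\mathbb E[\Psi(U^\circ_\infty)\Phi(U_\infty^\circ)].$$
Then for all bounded continuous $\Psi$,
$$\mathbb E[\Psi(Z);A_n]\to\mathbb E[\Psi(Z_\infty)\Phi(U_\infty)].$$

*Proof.* It suffices to prove the lower bound on the $\liminf$ for 1-Lipschitz $\Psi$ with values in $[0,1]$. The upper bound follows by passing to $A_n^c$. We make the exchange almost free by conditioning both gases on the same noisy observation of $U$.

**The observation.** Fix a large integer $K$. Let $\psi_k(s)=\psi(Ks-k)$, $|k|\le K$, be a smooth partition of unity near $I_4$, with $\psi$ supported in $[-1,1]$. For $o\in\mathbb R^{2K+1}$ define
$$\Pi U=K^{7/12}\big(\langle U,\psi_k\rangle\big)_k,\qquad \hat U(o)=K^{-7/12}\sum_ko_k\,\delta_{k/K},$$
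$$B(U)=K^{1/6}\sum_k\Big(\langle U,\psi_k\rangle^2+2K^2\big\langle U,(\zeta-\zeta(k/K))\psi_k\big\rangle^2\Big).$$
Let $\mathcal N$ be an independent standard Gaussian vector, with density $q$. Put $O=\Pi U_\infty+\mathcal N$ and $O^\circ=\Pi U^\circ_\infty+\mathcal N$.

By (3), $\mathbb EB(U_\infty)\le CK^{1/6}\cdot K\cdot K^{-4/3}=CK^{-1/6}$. Next, $|f-\sum_kf(k/K)\psi_k|\le\sup|f'|/K$ near $I_4$. Applying (3) to this difference for exponentials $f$, and adding the noise, gives
$$\mathbb E\|\hat U(O)-U_\infty\|^2\le CK^{-2}+CK^{-1/6}.$$
The same estimates hold on the circle. Consider the open sets
$$\mathcal G_o=\big\{Z:\ S<K^{1/40},\ \ \|U-\hat U(o)\|<K^{-1/20},\ \ B(U)<K^{-1/20}\big\}.$$
As $K\to\infty$, both $\mathbb P(Z_\infty\in\mathcal G_O)$ and $\mathbb P(Z^\circ_\infty\in\mathcal G_{O^\circ})$ tend to one.

**The cost of an exchange.** Suppose $Z,Z^\circ\in\mathcal G_o$. For large $n$ we have $(1+S+S^\circ)\Delta\le CK^{-1/40}$.

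Write $v=U^\circ-U$, $t_k=\zeta(k/K)$, $b_k=\langle v,\psi_k\rangle$ and $r_k=\langle v,(\zeta-t_k)\psi_k\rangle$. By (9),
$$\log\frac{q(o-\Pi U)\,q(o-\Pi U^\circ)}{q(o-\Pi\tilde U)\,q(o-\Pi\tilde U^\circ)}=-\Pi(\zeta v)\cdot\Pi((1-\zeta)v)=-K^{7/6}\sum_k(t_kb_k+r_k)\big((1-t_k)b_k-r_k\big).$$
This is at most $K^{7/6}\sum_k(|b_kr_k|+r_k^2)\le B(v)\le4K^{-1/20}$.

Abbreviate $q_o=q(o-\Pi U)$ in either gas, and put $\varepsilon_K=CK^{-1/40}$. The core of $\tilde\omega$ is that of $\omega^\circ$, and $\|\tilde Z-Z\|\le\varepsilon_K$. So (8) gives, for large $n$ and all $o$,
$$\mathbb E[\Psi q_o;\mathcal G_o,\text{regular}]\ \frac{\mathbb E^\circ[q_o;A_n,\mathcal G_o,\text{regular}]}{\mathbb E^\circ q_o}\le e^{\varepsilon_K}\,\mathbb E[(\Psi+\varepsilon_K)q_o;A_n].$$

**The limits.** Integrate over $o$ and let $n\to\infty$. Fatou's lemma, the portmanteau theorem and the hypothesis give
$$e^{\varepsilon_K}\Big(\liminf_n\mathbb E[\Psi;A_n]+\varepsilon_K\Big)\ge\mathbb E\big[\Psi(Z_\infty)\,\Theta_K(O);\ Z_\infty\in\mathcal G_O\big],$$
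where $\Theta_K$ is defined by
$$\Theta_K(O^\circ)=\mathbb E\big[\Phi(U^\circ_\infty)-\mathbf 1\{Z^\circ_\infty\notin\mathcal G_{O^\circ}\}\ \big|\ O^\circ\big].$$

As $K\to\infty$, $\hat U(O^\circ)\to U^\circ_\infty$ in probability. Approximating $\Phi$ in $L^1$ by bounded continuous functions, we obtain
$$\Theta_K(\Pi U^\circ_\infty+\mathcal N)-\Phi(U_\infty^\circ)\to0\quad\text{in probability}.$$
By (11), the same holds with $U_\infty$ in place of $U_\infty^\circ$. Since $|\Theta_K|\le1$, letting $K\to\infty$ completes the proof. ∎

*Proof of Theorem 4(2) and (3).* Any sequence $A_n$ satisfies the hypothesis of Proposition 5.1 along a subsequence, because $(U^\circ,\mathbf 1_{A_n})$ is tight. For (2), it therefore suffices to approximate the density of the law of $U_\infty$ with respect to that of $U^\circ_\infty$, in $L^1$, by a bounded continuous cylinder function $H$.

For (3), pass to a subsequence along which $\mathcal I_N$ shrinks to a point $s_0$ of the chart. Let $U_\infty,U^\circ_\infty$ be the limits for a fixed chain with $s_0$ in the interior of $I_0$. Apply Proposition 5.1 to a chain lying in a small neighbourhood $J$ of $s_0$. This gives
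$$\limsup d_{TV}(\xi,\xi^\circ)\le d_{TV}(U_\infty|_J,\,U^\circ_\infty|_J).$$

Near $s_0$, the field $U_\infty$ is Gaussian with $\operatorname{Var}\langle U_\infty,f\rangle\asymp\|f\|^2_{H^{-1/2}}$, by (K2). No nonzero element of $H^{-1/2}$ is supported at a point. Hence the Gaussian spaces generated by $U_\infty|_J$ decrease to $\{0\}$ as $J\downarrow\{s_0\}$, and the germ σ-field at $s_0$ is trivial. By (11) and backward martingale convergence, the right side tends to zero. ∎

## 6. The maximum in the bulk

**Proposition 6.1.** For continuous $\varphi\ge0$ with compact support in $(-1,1)$,
$$\max\varphi\,e^{\gamma(L_N-m_N)}\Longrightarrow\frac{2\pi^2c_\beta}{\mathcal E}\int\varphi\,\rho^2e^{\gamma b}\,d\mathsf M .$$

*Proof.* **Step 1: (2) holds jointly with $L^\circ\Rightarrow X^\circ$.** We combine a change of variables in the manner of [Joh] with the Cameron–Martin view of chaos in [Sha]. Let $\mathcal W(\varphi)$ be the left side of (2), with $M=N$.

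Let $f$ be a real trigonometric polynomial of mean zero. Choose a trigonometric polynomial $\psi$ whose conjugate function is $-2f$, and put $\tau(\theta)=\theta+\psi(\theta)/N$. Uniformly in $\theta,\theta'$,
$$\log\frac{|e^{\mathrm i\tau(\theta)}-e^{\mathrm i\tau(\theta')}|}{|e^{\mathrm i\theta}-e^{\mathrm i\theta'}|}=\frac{k_1(\theta,\theta')}N+\frac{k_2(\theta,\theta')}{N^2}+O(N^{-3}).$$
Here $k_1=\frac12(\psi(\theta)-\psi(\theta'))\cot\frac{\theta-\theta'}2$ and $k_2$ are trigonometric polynomials, and $\int k_1\,d\theta'/2\pi=f(\theta)$.

Apply $\tau$ to all particles. The new field at $\tau(\theta)$ is $L^\circ(\theta)+f(\theta)+o_{\mathbb P}(1)$, uniformly in $\theta$. The ratio $J$ of the new CβE density to the old one, including the Jacobian, satisfies
$$\log J=\beta\sum_jf(\theta_j)+c_f+O\Big(N^{-1}\big(1+\textstyle\sum_{1\le k\le C_f}|p_k|^2\big)\Big).$$
Under $J\,d\mathbb P^\circ$ the moved configuration is a CβE, and moving changes each $p_k$ by $O(1)$. So $J$ is tight under $J\,d\mathbb P^\circ$, which means that $J$ is uniformly integrable.

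Let $\ell_f$ be the Gaussian limit of $\beta\sum_jf(\theta_j)$. By (2) and the change of variables, every subsequential limit $(X^\circ,W)$ of $(L^\circ,\mathcal W(\varphi))$ satisfies, for bounded continuous $\Psi$,
$$\frac{\mathbb E[e^{\ell_f}\Psi(W)]}{\mathbb Ee^{\ell_f}}=\mathbb E\,\Psi\big(c_\beta\mathsf M^\circ(\varphi e^{-\gamma f})/\mathcal E\big).$$
By (K3), $\operatorname{Cov}(\ell_f,X^\circ(\theta))=-f(\theta)$. The Cameron–Martin formula shows that $(X^\circ,c_\beta\mathsf M^\circ(\varphi)/\mathcal E)$ satisfies the same identities. By uniqueness of Laplace transforms, they determine the joint law.

Rotation by $2\pi\bar u/N$ changes $\mathcal W(\varphi)$ by $o_{\mathbb P}(1)$. We may therefore add $\bar u$ as an independent coordinate. The convergence is then joint with $Z^\circ$.

**Step 2: a common chaos functional.** Take a bulk window such that the interior of $T(I_0)$ contains the support of $\varphi$. We keep the notation $T,T^\circ$ for the limiting charts. For a distribution $Y$ in the coordinate $s$, with mollifications $Y_\varepsilon$, define
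$$\mathcal M(Y)=\lim_{t\uparrow1}\frac1{1-t}\lim_{\varepsilon\downarrow0}\varepsilon^{t^2}e^{t\gamma Y_\varepsilon(s)}ds .$$
Take the limits along sequences for which they exist almost surely for the two fields below, and set $\mathcal M=0$ where they do not exist. For continuous $f$ we have $\mathcal M(Y+f)=e^{\gamma f}\mathcal M(Y)$.

If $Y$ has covariance $\beta^{-1}(-\log|s-s'|+k(s,s'))$, then
$$\tfrac12\gamma^2\operatorname{Var}Y_\varepsilon(s)=\log(1/\varepsilon)+k(s,s)+c_0+o(1),$$
where $c_0$ depends only on the mollifier. On the line, $T'=c_*/\rho$, $e^{k(s,s)}=1/(2T')$ and $ds=dx/T'$. On the circle, $e^{k(s,s)}=ds/d\theta=1/(2\pi c_*)$. Identifying fields and measures through the charts, (K4) gives
$$\mathcal M(X+b)=\frac{e^{c_0}}{2c_*^2}\,\rho^2e^{\gamma b}\,\mathsf M,\qquad \mathcal M(X^\circ)=\frac{e^{c_0}}{4\pi^2c_*^2}\,\mathsf M^\circ. \tag{12}$$
Put $c'=4\pi^2c_*^2e^{-c_0}c_\beta$, so that $c_\beta\mathsf M^\circ=c'\mathcal M(X^\circ)$.

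**Step 3: transfer.** Suppose weighted maxima converge jointly with $Z$ for every deterministic weight. Then they also converge for the random weights $\varphi e^{\pm\gamma h}$. Indeed, cover most of the range of $Z_\infty$ by finitely many continuity sets, on each of which $h$ is within $\varepsilon$ of a fixed function. Replacing $h$ by that function changes both the maximum and its limit by a factor between $e^{-\gamma\varepsilon}$ and $e^{\gamma\varepsilon}$.

By Lemma 3.1(c), $X^\circ=\Lambda[U^\circ_\infty]+h^\circ_\infty$. So Step 1 gives, on the circle and jointly with $U^\circ$,
$$\max\varphi\,e^{\gamma(\Lambda-m_N)}\Longrightarrow c'\,\mathcal M(\Lambda[U^\circ_\infty])(\varphi)/\mathcal E .$$
On rigid configurations the left side is a function of the core. Apply Proposition 5.1 to the event that this function is at most $t>0$, with
$$\Phi(U)=\exp\big(-c'\mathcal M(\Lambda[U])(\varphi)/t\big).$$
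The same convergence therefore holds on the line, with $U_\infty$ in place of $U^\circ_\infty$ and jointly with $Z$.

Finally insert the weight $e^{\gamma h}$, and use $X+b=\Lambda[U_\infty]+h_\infty$. The limit is $c'\mathcal M(X+b)(\varphi)/\mathcal E$, which by (12) is the claimed one. ∎

## 7. The centring

For $|x|\le1$ put $\kappa_x=\max(1-|x|,N^{-2/3})$ and $\ell_x=1/(N\sqrt{\kappa_x})$.

**Lemma 7.1.**

(a) For $|x|\le1$, and for $\eta=0$ or $\ell_x\le\eta\le\eta_0$,
$$\mathbb EL_N(x+\mathrm i\eta)=\tfrac14\big(\tfrac2\beta-1\big)\log(\kappa_x+\eta)+O(1).$$

(b) $\mathbb EL_N\to b$ locally uniformly on $(-1,1)$.

(c) $\operatorname{Var}L_N(-1+\mathrm iw)\le C\log(2/w)$ for $N^{-2/3}\le w\le\eta_0$.

*Proof.* For a smooth compactly supported $v$ and a smooth observable $Y$ of moderate growth, integration by parts gives
$$\mathbb E\Big[Y\Big(\sum_iv'(\lambda_i)+\frac\beta2\sum_{i\ne j}\frac{v(\lambda_i)-v(\lambda_j)}{\lambda_i-\lambda_j}-\frac{\beta N}2\sum_i(V'v)(\lambda_i)\Big)+\sum_iv(\lambda_i)\,\partial_iY\Big]=0. \tag{13}$$

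**The intensity is at most $C/\ell$ on $[x-\ell,x+\ell]$, where $\ell=\ell_x$.** Put $z=x+\mathrm i\ell$ and $Q=\sum_j\ell^2/|\lambda_j-z|^2$. By (K1), $\|Q\|_q\le C_q$.

Take $Y=1$ and $v=v_0-v_1$, where both $v_0$ and $v_1$ increase from $0$ to $1$ on $[x-\ell,x+\ell]$. Choose $v_1'\le1/\ell$, and leave $v_0$ arbitrary.

At most $5Q$ particles lie within $2\ell$ of $x$, and all difference quotients of $v$ are at least $-1/\ell$. For $|\lambda-x|\le\ell$, the other particles and the potential give
$$\Big|\sum_{|\lambda_j-x|>2\ell}\frac1{\lambda-\lambda_j}-\frac N2V'(\lambda)\Big|\le|D(z)|+\frac{C(1+Q)}\ell ,$$
because $N|2\mathfrak s+V'|(z)+N\ell\le C/\ell$. So (13) yields $\mathbb E\sum_iv_0'(\lambda_i)\le C/\ell$, which proves the claim.

Now
$$L_N(x)-L_N(x+\mathrm i\eta)=-\frac12\int\log\Big(1+\frac{\eta^2}{(\lambda-x)^2}\Big)d\nu. \tag{14}$$
At $\eta=\ell$ its expectation is $O(1)$. Use the intensity bound for $|\lambda-x|\le\ell$, and $Q$ for the other particles.

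**The loop equation.** Let $z=x+\mathrm i\eta$ with $\ell_x\le\eta\le\eta_0$. In (13) take $v=1/(\lambda-z)$, cut off just outside $[-1,1]$. For the observables used below, (K1) makes the cutoff error $O(1/N)$. We obtain
$$\mathbb E\,Y\Big[(2\mathfrak s+V')D+\big(\tfrac2\beta-1\big)\mathfrak s'+\mathcal R\Big]=\frac2{\beta N}\,\mathbb E\sum_i\frac{\partial_iY}{\lambda_i-z}+O(1/N), \tag{15}$$
where
$$\mathcal R=\frac{D^2+(\frac2\beta-1)D'}N+\int\frac{V'(\lambda)-V'(z)}{\lambda-z}\,d\nu ,$$
with the same cutoff in the last integrand. By (K1), Cauchy's formula and (4), $\|\mathcal R\|_2\le C(1+N^{-1}\eta^{-2})$. Also, by (K1),
$$|2\mathfrak s+V'|\asymp\sqrt{\kappa_x+\eta},\qquad \frac{\mathfrak s'}{2\mathfrak s+V'}=\frac z{2(z^2-1)}+O\big((\kappa_x+\eta)^{-1/2}\big).$$

(a) Taking $Y=1$ in (15) gives
$$\Big|\partial_\eta\Big(\mathbb EL_N(z)-\tfrac14\big(\tfrac2\beta-1\big)\log|z^2-1|\Big)\Big|\le\frac{C}{\sqrt{\kappa_x+\eta}}\Big(1+\frac1{N\eta^2}\Big). \tag{16}$$
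The right side has a bounded integral over $[\ell_x,\eta_0]$. At $\eta=\eta_0$, all moments of $L_N$ are bounded by (4) and (K1). Together with the bound on (14), this proves (a).

(b) Let $x_N\to x\in(-1,1)$ and fix $K$. The intensity of the points $N\rho(x)(\lambda_j-x_N)$ is bounded on $[-cN,cN]$. It converges vaguely to Lebesgue measure, by Theorem 4(3), (K3) and the moment bounds on $Q$. So the expectation of (14), at $x_N$ and $\eta=K/N$, tends to zero.

By (16), moving from height $K/N$ to a fixed height $\eta$ changes the mean by $O(1/K+\eta)$. By (K2) and (4), $\mathbb EL_N(x_N+\mathrm i\eta)\to b(x+\mathrm i\eta)$. Now let $K\to\infty$ and $\eta\to0$.

(c) Take $Y=L_N(-1+\mathrm iw)-\mathbb EL_N(-1+\mathrm iw)$ and $z=-1+\mathrm i\eta$ with $\eta\ge w$. Then $|\partial_iY|\le1/|\lambda_i+1-\mathrm iw|$.

By (K1), $\mathbb E\#\{j:|\lambda_j+1|\le t\}\le CNt^{3/2}$ for $t\ge N^{-2/3}$. A dyadic sum then bounds the right side of (15) by $C\eta^{-1/2}$. Hence
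$$|\mathbb E[YD(z)]|\le C\|Y\|_2\,\eta^{-1/2}\big(1+N^{-1}\eta^{-2}\big)+C/\eta .$$
Integrating over $[w,\eta_0]$ gives $\|Y\|_2^2\le C\|Y\|_2+C\log(2/w)$. ∎

## 8. The edges

We need an exponential upper tail on the circle. It follows from a barrier argument of the kind used in [CMN].

**Lemma 8.1.** If $M\ge4$ is a power of two and $t\ge0$, then $\mathbb P^\circ(\max L^\circ>m_M+t)\le Ce^{-\gamma t/2}$.

*Proof.* **A ballot bound** (following an argument of [DSW]). Let $W_k$ have independent centred increments, with variances bounded below and a uniformly bounded exponential moment. We claim that for $a\ge1$,
$$\pi_m:=\mathbb P(W_k\le a+k^{1/4}\text{ for all }k\le m)\le Ca/\sqrt m. \tag{17}$$

Let $\tau$ be the first violation, truncated at $m$. By Harris's inequality, $\mathbb E(W_\tau)_-\ge\pi_m\,\mathbb E(W_m)_-\ge c\sqrt m\,\pi_m$. Optional stopping gives
$$\mathbb E(W_\tau)_-=\mathbb E(W_\tau)_+\le a+2\mathbb E\tau^{1/4}+\sum_k\mathbb E\big(|W_k-W_{k-1}|-k^{1/4}\big)_+ .$$
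Thus $\sqrt m\,\pi_m\le Ca+C\sum_{k<m}k^{-5/4}(\sqrt k\,\pi_k)$. Gronwall's lemma gives (17).

**The random walk.** We use the Killip–Nenciu model [KN]; see [CMN, §2]. It provides polynomials $\Phi_j^*$ of degree at most $j$ such that $\max e^{L^\circ}\le2\max_{|z|=1}|\Phi^*_{M-1}|$. For fixed $|z|=1$, the process $\log|\Phi_j^*(z)|$ has the law of $\sum_{i<j}\log|1-\alpha_i|$, where the $\alpha_i$ are independent and
$$\mathbb E|1-\alpha_i|^t=\frac{\Gamma(1+\beta_i)\Gamma(1+\beta_i+t)}{\Gamma(1+\beta_i+t/2)^2},\qquad \beta_i=\tfrac\beta2(i+1).$$
Put $W_k(z)=\gamma\log|\Phi^*_{2^k-1}(z)|-2k\log2$. For complex $t$ near $1$,
$$\log\mathbb Ee^{t(W_k-W_{k-1})}=(t^2-2t)\log2+O(2^{-k}).$$
So $\mathbb Ee^{W_K}\asymp2^{-K}$. Under the law tilted by $e^{W_K}$, the increments have means $O(2^{-k})$, and after centring they satisfy the hypotheses of (17).

**Induction.** We show by induction on $K$ that, for a large constant $A$ and all $y\ge0$,
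$$\mathbb P\big(\max_zW_K>y-\tfrac32\log K\big)\le Ae^{-y/2}.$$
For $1\le k<K$ put $b_k=y-\frac32\log k+4+4\log\min(k,K-k)$. By induction, the probability that $\max W_k>b_k$ for some $k<K$ is at most
$$2e^{-2}Ae^{-y/2}\sum_kk^{-2}\le\tfrac12Ae^{-y/2}.$$

Suppose this does not happen and that $\max W_K>y-\frac32\log K$. By Bernstein's inequality, one of the $2^{K+3}$ roots of unity of that order satisfies
$$W_K>y_*:=y-\tfrac32\log K-\gamma\log2,\qquad W_k\le b_k\quad(k<K).$$
Fix such a point and work under the tilted law. Split the walk into thirds.

- By (17), the barrier on the first third has probability $O((1+y)/\sqrt K)$.
- On the last third we need $W_{K-l}-W_K\le C+4\log l$, which has probability $O(1/\sqrt K)$.
- Given the increments in these two parts, $W_K$ lies in a specified unit interval with probability $O(1/\sqrt K)$, by Berry–Esseen.

Undo the tilt, and sum over unit intervals above $y_*$ and over the roots of unity. The total is at most $Ce^{-y_*}(1+y)K^{-3/2}\le C(1+y)e^{-y}$, with $C$ independent of $A$. For large $A$ this is at most $\frac12Ae^{-y/2}$, which starts and closes the induction.

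Since $\gamma m_{2^K}=2K\log2-\frac32\log K+O(1)$, the lemma follows. ∎

**Proposition 8.2.** For every $t$,
$$\lim_{\delta\to0}\limsup_{N\to\infty}\ \mathbb P\Big(\sup_{1-\delta\le|x|\le1}(L_N-\mathbb EL_N)>m_N-t\Big)=0.$$
If $\beta<38+12\sqrt{10}$, the same holds with $L_N$ in place of $L_N-\mathbb EL_N$.

*Proof.* By reflection it suffices to treat the left edge. Take edge windows with
$$n_k=2^{\lfloor\log_2N\rfloor-k},\qquad w_k=(n_k/N)^{2/3},\qquad I_0=[-\tfrac34,\tfrac34].$$
Consecutive intervals $T_k(I_0)$ overlap. Fix large constants $k_0$ and $n_*$, and consider the indices $k\ge k_0$ with $n_k\ge n_*$. For a fixed $c_1>0$,
$$m_N-m_{n_k}\ge4c_1k. \tag{18}$$

Put $z_k=-1+\mathrm iw_k$ and $Y_k=L_N(z_k)-\mathbb EL_N(z_k)$. By Lemma 7.1(a), on $T_k(I_0)$,
$$L_N-\mathbb EL_N\le\max_{I_0}\Lambda+\sup|h-L_N(z_k)|+Y_k+C .$$
We bound the three random terms in turn.

*First term.* Apply Corollary 4.3 with $r=k^{1/3}$, and then Lemma 8.1 to the circle of size $4n_k$. With Lemmas 3.1 and 3.2, this gives
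$$\mathbb P\big(\max_{I_0}\Lambda>m_{n_k}+c_1k\big)\le Cn_k^{-\epsilon}+Ck^{-2}+Ce^{Ck^{2/3}-ck}.$$

*Second term.* By Lemma 3.1(a), it exceeds $c_1k$ with probability at most $Ck^{-2}$.

*Third term.* We have $\|Y_k\|_2\le C\sqrt k$ by Lemma 7.1(c), and $\|Y_{k+1}-Y_k\|_2\le C$ by (K1). Hence $\|\max_{j^2\le k<(j+1)^2}|Y_k|\|_2\le Cj$. By Chebyshev's inequality, the probability that $Y_k>c_1k$ for some $k\ge k_0$ is at most $Ck_0^{-1/2}$.

Summing, we find that outside an event of probability $C(k_0^{-1/2}+n_*^{-\epsilon})$,
$$L_N-\mathbb EL_N\le m_N-c_1k_0+C\quad\text{on all these windows.}$$

There remains the interval $0\le x+1\le C(n_*)N^{-2/3}$. By (14), $L_N(x)\le L_N(x+\mathrm iN^{-2/3})+O(1)$ there. By (K1), the right side is $L_N(-1+\mathrm iN^{-2/3})+O_{\mathbb P}(1)$, uniformly in $x$. Lemma 7.1(a) and (c) then give $L_N-\mathbb EL_N\le O_{\mathbb P}(\sqrt{\log N})$ on this interval. Letting $N\to\infty$, and then $k_0,n_*\to\infty$, proves the first statement.

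For the second, put $\mu=\frac16(1-\frac2\beta)$. By Lemma 7.1(a), $\mathbb EL_N=\mu\log(N/n_k)+O(1)$ on $T_k(I_0)$, and $\mathbb EL_N=\mu\log N+O(1)$ on the remaining interval. A direct computation shows that
$$\mu<\sqrt{2/\beta}\iff\beta<38+12\sqrt{10}.$$
In that range, for large $n_*$ and a smaller $c_1$, (18) remains true after subtracting $\mu\log(N/n_k)$ from its left side. Also $m_N-\mu\log N\ge c\log N$. The same proof applies. ∎

## 9. Conclusion

*Proof of Theorem 1.* If $\varphi$ has compact support in $(-1,1)$, apply Proposition 6.1 to $\varphi e^{-\gamma b}$ and use Lemma 7.1(b). For general $\varphi$, multiply by cutoffs increasing to one on $(-1,1)$. Proposition 8.2 controls the left side, and monotone convergence controls the right side. ∎

*Proof of Theorem 3.* Let $\beta<38+12\sqrt{10}$. Propositions 6.1 and 8.2 give in the same way
$$\gamma\big(\max L_N-m_N\big)\Longrightarrow-\log\mathcal E+\log\Big(2\pi^2c_\beta\int\rho^2e^{\gamma b}\,d\mathsf M\Big).$$
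The integral is positive by (K4). It is finite because those two propositions show that the left side is tight from above.

Now let $\beta\ge38+12\sqrt{10}$, so that $\mu\log N\ge m_N$. By [BMP, Theorem 1.8], $(L_N(-1)-\mu\log N)/\sqrt{\log N}$ converges to a nondegenerate centred Gaussian. Hence $\max L_N-m_N$ exceeds $\sqrt{\log N}$ with probability bounded away from zero. ∎

*Proof of Corollary 2.* Here $\rho^2$ is proportional to $1-x^2$. Put $\mathcal Z=\int(1-x^2)\,d\mathsf M$, and let $\mathcal N$ be an independent centred Gaussian of variance $4\log2$. In the coordinate $t=(1+x)/2$, the field $\gamma X+\mathcal N$ has covariance $-2\log|t-t'|$.

Remy and Zhu [RZ, Theorem 1.1] computed all negative moments of the subcritical chaos of this field with weight $t^a(1-t)^b$. Take $a=b=1$, normalize as in (1), and let their parameter tend to its critical value. Their formula converges for every negative moment, which gives uniform integrability. The limit is
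$$\mathbb E\big(e^{\mathcal N}\mathcal Z\big)^{-s}=C_1C_2^{\,s}\,\frac{G(2s+6)}{G(s+1)\,G(s+3)^2\,G(s+6)},\qquad s\ge0.$$

The duplication formula for $G$ reads
$$G(2s+6)=C_3C_4^{\,s}\,2^{2s^2}\,\Gamma(s+3)\,G(s+3)^2\,G(s+\tfrac72)^2 .$$
The factor $2^{2s^2}$ equals $\mathbb Ee^{-s\mathcal N}$ and cancels. Finally, $e^{y}$ is a constant multiple of $\mathcal E/\mathcal Z$, and $\mathbb E\mathcal E^s=\Gamma(s+1)$. ∎

## References

- [AZ] F. Augeri, O. Zeitouni, *Maximum of the characteristic polynomial of random Jacobi matrices*, preprint (2025).
- [Ber] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).
- [BEY] P. Bourgade, L. Erdős, H.-T. Yau, *Universality of general β-ensembles*, Duke Math. J. 163 (2014).
- [BFG] F. Bekerman, A. Figalli, A. Guionnet, *Transport maps for β-matrix models and universality*, Comm. Math. Phys. 338 (2015).
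- [BLS] F. Bekerman, T. Leblé, S. Serfaty, *CLT for fluctuations of β-ensembles with general potential*, Electron. J. Probab. 23 (2018).
- [BLZ] P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, Geom. Funct. Anal. 35 (2025).
- [BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022); arXiv:2103.06841.
- [BSZ] P. Bourgade, M. Sodin, O. Zeitouni, *The Paley–Wiener excess and a local law for the Sine$_\beta$ process*, arXiv:2611.12602.
- [CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, Duke Math. J. 170 (2021).
- [CM] D. Cordero-Erausquin, B. Maurey, *Some extensions of the Prékopa–Leindler inequality using Borell's stochastic approach*, Studia Math. 238 (2017).
- [CMN] R. Chhaibi, T. Madaule, J. Najnudel, *On the maximum of the CβE field*, Duke Math. J. 167 (2018).
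- [DSW] D. Denisov, A. Sakhanenko, V. Wachtel, *First-passage times for random walks with nonidentically distributed increments*, Ann. Probab. 46 (2018).
- [FHK] Y. Fyodorov, G. Hiary, J. Keating, *Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function*, Phys. Rev. Lett. 108 (2012).
- [FS] Y. Fyodorov, N. Simm, *On the distribution of the maximum value of the characteristic polynomial of GUE random matrices*, Nonlinearity 29 (2016).
- [JM] T. Jiang, S. Matsumoto, *Moments of traces of circular beta-ensembles*, Ann. Probab. 43 (2015).
- [Joh] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).
- [KN] R. Killip, I. Nenciu, *Matrix models for circular ensembles*, Int. Math. Res. Not. (2004).
- [KS] R. Killip, M. Stoiciu, *Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles*, Duke Math. J. 146 (2009).
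- [LNPZ] G. Lambert, J. Najnudel, E. Paquette, O. Zeitouni, *The mass of the critical CβE chaos*, arXiv:2611.38764.
- [LP] G. Lambert, E. Paquette, *The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices*, Probab. Theory Related Fields 173 (2019).
- [MMR] M. Madiman, J. Melbourne, C. Roberto, *Four function theorems through optimal transport and entropic analogs*, arXiv:2512.19003.
- [Pow] E. Powell, *Critical Gaussian multiplicative chaos: a review*, arXiv:2006.13767.
- [PZ] E. Paquette, O. Zeitouni, *The extremal landscape for the CβE ensemble*, arXiv:2209.06743.
- [RZ] G. Remy, T. Zhu, *The distribution of Gaussian multiplicative chaos on the unit interval*, Ann. Probab. 48 (2020).
- [Sha] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).
- [Shc1] M. Shcherbina, *Fluctuations of linear eigenvalue statistics of β matrix models in the multi-cut regime*, J. Stat. Phys. 151 (2013).
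- [Shc2] M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, J. Math. Phys. 55 (2014).
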